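\documentclass[reqno,10pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
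\newcommand{\one}{\mathbf{1}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Hf}{\operatorname{Hf}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\AC}{\mathrm{AC}^0}

\begin{document}

\title[Local uniformity against circuits]{Local Uniformity of the M\"obius Function Against Circuits Along Short Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a prime $p$ and any power of two $T$, we bound
$$\frac1{HX}\sum_{x\leq X}\sup_f\Big|\sum_{0\leq h<H}\mu(x+Th)f(h)\Big|,$$
where $f$ ranges over the functions of probabilistic degree $(\log H)^{o(1)}$ over $\bF_p$ in the binary digits of $h$. These include all bounded depth circuits of size $\exp((\log H)^{o(1)})$ with gates that count modulo $p$. The supremum is inside the average, and the bound tends to zero as $H\to\infty$, uniformly in $X\geq TH$. The result extends to all bounded multiplicative functions that do not correlate with certain explicit characters.
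\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $\mu$ be the M\"obius function, equal to $(-1)^k$ on products of $k$ distinct primes and to $0$ on integers that are not squarefree. The M\"obius randomness law \cite{IK04} predicts that $\mu$ has negligible correlation with every bounded sequence of low complexity. Sarnak \cite{Sa09} measures complexity by topological entropy. Kalai \cite{K11} proposed to measure it by the size of a circuit that computes the sequence from binary digits.

A much stronger form of the law is local: the test sequence may be chosen anew on each short interval. For nilsequences this is the following conjecture. Tao \cite{T17} showed that its logarithmically averaged form is equivalent to those of the conjectures of Sarnak and Chowla.

\begin{conjecture}[Local uniformity]\label{ConjLocal}
Let $G/\Gamma$ be a nilmanifold and $F$ a Lipschitz function on it. As $H\to\infty$ with $H\leq X$,
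$$\frac1{HX}\sum_{x\leq X}\ \sup_{g\in G,\,y\in G/\Gamma}\Big|\sum_{0\leq h<H}\mu(x+h)F(g^hy)\Big|\to0.$$
\end{conjecture}

On a single long interval, Davenport \cite{D37} treated linear phases and Green--Tao \cite{GT12} all nilsequences. On almost all short intervals, Matom\"aki--Radziwi\l\l\ \cite{MR16} treated the constant sequence, Matom\"aki--Radziwi\l\l--Tao \cite{MRT15} linear phases, and He--Wang \cite{HW19} all nilsequences. In the last two results the supremum stays outside the average over $x$. Moving it inside has proved much harder. This was done for $H\geq X^\theta$ in \cite{MRT20,MRTTZ23}, and for linear phases in some shorter ranges by Walsh \cite{W23} and Pilatte \cite{P26}. For $H$ growing arbitrarily slowly, Kanigowski--Lema\'nczyk--Richter--Ter\"av\"ainen \cite{KLRT23} allow a supremum over a closed null set of frequencies.

The literature on the computational side concerns long intervals. Green \cite{G12} proved that $\mu$ is orthogonal to bounded depth circuits of polynomial size with AND, OR and NOT gates. Mauduit--Rivat \cite{MR10,MR15} handled the Thue--Morse and Rudin--Shapiro sequences, and Bourgain \cite{B13a,B13b} all Walsh functions and all monotone functions. The next classes are polynomials over $\bF_p$ of growing degree in the digits, and $\AC[p]$ circuits, which may also use gates that count modulo $p$. Orthogonality to them on a long interval is conjectured in \cite[Conjectures 1.6 and 1.7]{KKV26}. Methods based on repeated differencing lose exponentially in the degree, and so do not reach these classes.

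We prove the analogue of Conjecture \ref{ConjLocal} for these classes, in the whole range $H\leq X$.

\begin{definition}
Let $\cP_p(H,D)$ be the set of functions $f:\{0,\dots,H-1\}\to\{0,1\}$ of probabilistic degree at most $D$ over $\bF_p$. That is, there is a random polynomial $\Pi$ over $\bF_p$, of degree at most $D$ in the binary digits of $h$, with $\Pr(\Pi(h)\neq f(h))\leq\frac13$ for every $h$.
\end{definition}

\begin{theorem}\label{ThmMain}
Let $p$ be a prime and $T\in\{1,2,4,\dots\}$. For all integers $H\geq4$, $D\geq2$ and $X\geq TH$,
\begin{equation}\label{EqMain}
\frac1{HX}\sum_{x\leq X}\ \sup_{f\in\cP_p(H,D)}\Big|\sum_{0\leq h<H}\mu(x+Th)f(h)\Big|\ll_p\Big(\frac{\log D}{\log\log H}\Big)^{1/64}.
\end{equation}
The same holds for the Liouville function.
\end{theorem}

The case $T=1$ is that of short intervals. Other values of $T$ let $h$ occupy any window of consecutive digits.

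\begin{corollary}\label{CorCircuit}
The bound \eqref{EqMain} holds with the supremum over all phases $e^{2\pi i\Pi(h)/p}$, where $\Pi$ is a polynomial over $\bF_p$ of degree at most $D$ in the digits of $h$. With the supremum over all $\AC[p]$ circuits of depth $d$ and size $S\geq4$, the left side of \eqref{EqMain} is $\ll_p(d\log\log S/\log\log H)^{1/64}$.
\end{corollary}

Since the test function may depend arbitrarily on the digits outside the window, the local statement has global consequences that go beyond small circuits.

\begin{corollary}\label{CorGlobal}
Let $X=2^n$, and let $\phi$ be any function on $\{0,\dots,X-1\}=\{0,1\}^n$. Suppose that $1\leq I\leq n/4$ and
$$\sum_{i=0}^{n-1}\Pr_x\big(\phi(x)\text{ changes when the $i$-th digit of $x$ is flipped}\big)\leq I.$$
For each value $y$ of $\phi$ let $f_y\in\cP_p(X,D)$. Then
$$\frac1X\Big|\sum_{0<x<X}\mu(x)f_{\phi(x)}(x)\Big|\ll_p\Big(\frac{\log D}{\log(n/I)}\Big)^{1/64}.$$
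\end{corollary}

Constant $\phi$ gives orthogonality to $\AC[p]$ and to polynomials of degree $n^{o(1)}$. More generally, the circuit may receive as extra inputs $n^{1/2-\delta}$ arbitrary monotone or linear threshold functions of the digits, as each contributes at most $\sqrt n$ to $I$. Constant $f_y$ covers all Boolean functions of average sensitivity $o(n)$, whereas \cite{B13b} reaches $n^{2/3-\delta}$.

\begin{corollary}\label{CorLegendre}
Let $N\neq p$ be an odd prime, $\delta>0$ and $X\geq N^{1/4+\delta}$. Then \eqref{EqMain} holds for the Legendre symbol $\big(\frac\cdot N\big)$ in place of $\mu$, with a constant depending on $p$ and $\delta$.
\end{corollary}

The closest earlier result of this type that we know is Kopparty's \cite{Ko11}, for the cubic character on the whole of $\bF_{2^n}$.

\begin{remark}
All of the above follows from Theorem \ref{ThmGeneral}, which applies to every $1$-bounded multiplicative function. It shows that local correlation with $\cP_p(H,D)$ forces global correlation with some $\chi(n)n^{i\tau}$, where the modulus of $\chi$ has no prime factors other than $2$ and $p$.
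\end{remark}

\begin{remark}
When $H\geq X^\theta$, the family $\cP_p(H,D)$ has far more than $X$ members, already for bounded $D$. A family of that size could contain every pattern that $\mu$ exhibits. So Theorem \ref{ThmMain} cannot follow from a count of the test functions, and the proof has to use their algebraic structure.
\end{remark}

\begin{remark}
Our results have the following limits. The bound tends to zero only for $D=(\log H)^{o(1)}$, whereas explicit functions such as majority are hard to approximate up to degree about $\sqrt{\log H}$; see \cite{CHLLTV26} for recent strong bounds of this kind. The method says nothing about sums over primes, about gates with two different prime moduli, or about Conjecture \ref{ConjLocal} itself.
\end{remark}

We now describe the proof. Section \ref{SecBackground} collects facts about polynomials on the cube. Section \ref{SecDefect} introduces the \emph{defect} of a Boolean function, a numerical substitute for its degree which tolerates errors and is subadditive. In Section \ref{SecSeparation}, an energy increment replaces the test function by a function $g$ such that the dilates $g(a\,\cdot)$ nearly agree, up to constants, for most primes $a$ in some range. This takes the place of the bilinear criterion of \cite{Ka86,BSZ13}. We split $g$ into a locally periodic part and a remainder. The first is treated in Section \ref{SecMajor} by a theorem of Klurman--Mangerel--Ter\"av\"ainen.

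Section \ref{SecMinor} shows that the remainder is small. Call a vector $\by$ tame if $z\mapsto g(x+Tz\cdot\by)$, $z\in\{0,1\}^k$, has small defect for most $x$. Vectors whose entries have well separated digits are tame. Sums of tame vectors are tame, by subadditivity. Tameness also survives multiplication by a ratio $a'/a$ of two of the primes, by an equidistribution statement proved in Section \ref{SecProp}. These operations generate constant vectors $(y,\dots,y)$, and a constant vector is tame only if $g$ is nearly periodic. Section \ref{SecFinal} concludes.

The use of Hilbert functions goes back to Smolensky \cite{Sm87,Sm93}. Lemma \ref{LemSlices} is a version for matrix ranks of a lemma of Heged\H us \cite{He10} and of its robust form due to Srinivasan \cite{Sr22}. Multiplying by a sparse integer in order to collect many bits in one position is a device of Furst--Saxe--Sipser \cite{FSS84}.

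\begin{notation}
Implied constants may depend on $p$ and on nothing else. $\E_{n\leq Y}$ is the average over the integers $1\leq n\leq Y$. Polynomials have coefficients in $\bF_p$ and are regarded as functions on a cube $\{0,1\}^k$. We write $|z|=\sum_iz_i$ and $z^A=\prod_{i\in A}z_i$. The letter $a$ denotes a prime unless stated otherwise.
\end{notation}

\section{Background on polynomials on the cube}\label{SecBackground}

The test functions chosen on different intervals will be glued into one function on $\bZ$.

\begin{hypothesis}\label{HypMain}
$p,T,H,D,X$ are as in Theorem \ref{ThmMain}, $m=\lfloor\log_2H\rfloor$, and $\beta$ is a multiplicative function with $|\beta|\leq1$. The set $\bZ$ is partitioned into \emph{blocks} $\{x+Th:0\leq h<H\}$, and $f:\bZ\to\{0,1\}$ is such that, on each block, $h\mapsto f(x+Th)$ lies in $\cP_p(H,D)$.
\end{hypothesis}

\begin{lemma}\label{LemTranslate}
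Under Hypothesis \ref{HypMain}, for every $x\in\bZ$ there is a random $\{0,1\}$-valued polynomial $\Pi$, of degree $O(D\log^2m)$ in the digits of $h$, such that $\Pr(\Pi(h)\neq f(x+Th))\leq1/m$ for each $0\leq h<2^m$.
\end{lemma}

\begin{proof}
A conjunction of literals asserts that certain affine forms $L_i$ vanish. Following Razborov \cite{R87}, take independent uniform $c_{\nu i}\in\bF_p$. The polynomial $\prod_{\nu\leq K}(1-(\sum_ic_{\nu i}L_i)^{p-1})$ computes the conjunction at a given point with error probability at most $p^{-K}$.

A comparison of $h$, or of its lowest digits, with a constant is a sum of at most $m+1$ conjunctions. Every carry in the addition of a constant to $h$ is such a comparison. Our progression meets at most two blocks. So, according to the outcome of one more comparison, $f(x+Th)$ equals $f_1(h+c_1)$ or $f_2(h+c_2)$, where $f_1,f_2\in\cP_p(H,D)$ and the additions are modulo $2^{m+1}$.

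With $K=O(\log m)$, all $O(m^2)$ conjunctions are correct with probability at least $1-\frac1{2m}$. The majority of $O(\log m)$ independent copies of the $(p-1)$-th power of the polynomial for $f_i$ has error at most $\frac1{2m}$. Compose these polynomials and raise the result to the power $p-1$.
\end{proof}

For $S\subseteq\{0,1\}^k$, the \emph{Hilbert function} $\Hf_S(i)$ is the dimension of the space of restrictions to $S$ of polynomials of degree at most $i$. Put
$$\td(S)=\sum_{i\geq0}\big(|S|-\Hf_S(i)\big).$$
A basis of $\bF_p^S$ has at most $\Hf_S(i)$ members of degree at most $i$. Hence, in any family of polynomials that spans $\bF_p^S$, the sum of the degrees is at least $\td(S)$. The greedy algorithm gives a basis of monomials for which equality holds. In particular $\td(\{0,1\}^k)=2^kk/2$.

Let $\Sigma_s=\{z\in\{0,1\}^k:|z|=s\}$. Call $A\subseteq\{1,\dots,k\}$ a \emph{ballot set} if $|A\cap\{1,\dots,l\}|\leq l/2$ for all $l$. For $0\leq i\leq k/2$, the family $\cB_i$ of ballot sets of size $i$ has $b_i=\binom ki-\binom k{i-1}$ members. Part (i) below is due to Heged\H us--R\'onyai \cite{HR03}; we include the short proof.

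\begin{lemma}\label{LemBallot}\leavevmode
\begin{enumerate}[(i)]
\item The monomials $z^A$, with $A$ a ballot set and $|A|\leq\min(s,k-s)$, form a basis of $\bF_p^{\Sigma_s}$.
\item Let $J\subseteq\{0,\dots,k\}$. For each $i\leq k/2$ let $\Psi_i$ be a family of functions on $J$ whose restrictions span the functions on $J\cap[i,k-i]$. Then the products $z^A\psi(|z|)$, with $i\leq k/2$, $A\in\cB_i$ and $\psi\in\Psi_i$, span the functions on $\bigcup_{s\in J}\Sigma_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The number of monomials is $|\Sigma_s|$, so it suffices to show that they span. Subsets of ballot sets are ballot sets, so their span is invariant under $z\mapsto\one-z$. We may therefore assume $1\leq s\leq k/2$, and we induct on $k$. The monomials that omit $z_k$ span the functions on $\Sigma_s\cap\{z_k=0\}$. The monomials $z^Az_k$, with $A$ a ballot set in $\{1,\dots,k-1\}$ of size at most $s-1$, vanish there and span the functions on $\Sigma_s\cap\{z_k=1\}$.

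(ii) We show by induction on $i$ that the span contains $z^A\psi(|z|)$ for $A\in\cB_i$ and \emph{every} function $\psi$ on $J$. By (i), this suffices. Subtracting a combination of members of $\Psi_i$, we may assume that $\psi$ vanishes on $[i,k-i]$. The product is then supported on slices with $\min(s,k-s)<i$. By (i) it is a combination of functions $z^{A'}1_{|z|=s}$ with $A'$ a ballot set and $|A'|<i$, and these lie in the span by induction.
\end{proof}

We shall use three facts about the functions $u\mapsto\binom ul\bmod p$. First, $\binom{|z|}l$ is a polynomial of degree at most $l$ in $z$. Second, those with $l\leq\lambda$ form a basis of the functions on any $\lambda+1$ consecutive integers. Third, if $Q$ is a power of $p$, those with $l<Q$ span the $Q$-periodic functions, by Lucas's theorem.

\section{The defect of a Boolean function}\label{SecDefect}

\begin{definition}
The \emph{defect} of $\Phi:\{0,1\}^k\to\{0,1\}$ is
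$$\Delta(\Phi)=\frac k2-2^{-k}\big(\td(\Phi^{-1}(0))+\td(\Phi^{-1}(1))\big).$$
\end{definition}

It is unchanged by the substitution $z\mapsto\one-z$, and it vanishes on constants.

\begin{lemma}\label{LemBasic}\leavevmode
\begin{enumerate}[(i)]
\item If $\Phi$ is a polynomial of degree at most $D$, then $\Delta(\Phi)\leq D$.
\item If $\Phi$ and $\Phi'$ differ at $\gamma2^k$ points, then $|\Delta(\Phi)-\Delta(\Phi')|\leq2\sqrt{k\gamma}$. In particular $|\Delta(\Phi)|\leq2\sqrt k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take optimal bases for the two level sets, and multiply them by $1-\Phi$ and $\Phi$ respectively. This gives a basis for the whole cube, whence $2^kk/2\leq\td(\Phi^{-1}(0))+\td(\Phi^{-1}(1))+2^kD$.

(ii) The quantity $\kappa(S)=|S|k/2-\td(S)$ is the maximum of $\sum(k/2-|A|)$ over monomial bases $\{z^A\}$ of $\bF_p^S$. Let $S\subseteq S'$ with $|S'\setminus S|=t$. A monomial basis for $S$ extends to one for $S'$ by adding $t$ monomials. A monomial basis for $S'$ reduces to one for $S$ by deleting $t$ monomials. Since $\sum_A(k/2-|A|)^2=2^kk/4$, Cauchy--Schwarz gives $|\kappa(S')-\kappa(S)|\leq\frac12(t2^kk)^{1/2}$. Now compare $\Phi^{-1}(c)$ and $\Phi'^{-1}(c)$ with their intersection, for $c=0,1$.
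\end{proof}

The next lemma says that a function which has small defect in each of two groups of variables has small defect jointly.

\begin{lemma}\label{LemSubadd}
For a Boolean function $\Psi$ on $\{0,1\}^k\times\{0,1\}^{k'}$,
$$\Delta(\Psi)\leq\E_{z'}\Delta(\Psi(\cdot,z'))+\E_z\Delta(\Psi(z,\cdot)).$$
\end{lemma}

\begin{proof}
Let $S$ be a level set, with sections $S_{z'}=\{z:(z,z')\in S\}$ and $S^z=\{z':(z,z')\in S\}$. Take an optimal monomial basis $\{z^Az'^{A'}\}$ for $S$. Its members with $|A|\leq i$ are independent, and have degree at most $i$ on each $S_{z'}$. So there are at most $\sum_{z'}\Hf_{S_{z'}}(i)$ of them. Summing over $i$ gives $\sum|A|\geq\sum_{z'}\td(S_{z'})$. In the same way $\sum|A'|\geq\sum_z\td(S^z)$. Thus
$$\td(S)\geq\sum_{z'}\td(S_{z'})+\sum_z\td(S^z),$$
and we add these inequalities for the two level sets.
\end{proof}

For $t\in\{-1,0,1\}^k$ let $\Omega_t=\{(z,z')\in\{0,1\}^k\times\{0,1\}^k:z-z'=t\}$ and $I(t)=\{i:t_i=0\}$. Then $\Omega_t$ is a cube with coordinates $z_i=z_i'$, $i\in I(t)$.

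\begin{lemma}\label{LemDiagonal}
For a Boolean function $\Psi$ on $\{0,1\}^k\times\{0,1\}^k$,
$$\sum_t4^{-k}|\Omega_t|\,\Delta(\Psi|_{\Omega_t})\leq\Delta(\Psi).$$
\end{lemma}

\begin{proof}
Order the vectors $t$ lexicographically, with $0\prec-1\prec1$. The polynomial
$$N_t=\prod_{t_i=-1}(z_i'-z_i)\prod_{t_i=1}z_i(1-z_i')$$
equals $1$ on $\Omega_t$ and vanishes on $\Omega_{t'}$ for $t'\prec t$. Let $n_t$ be its degree. Given $S$, multiply an optimal basis for each $S\cap\Omega_t$ by $N_t$. By triangularity we obtain a basis for $S$, so
$$\td(S)\leq\sum_t\big(\td(S\cap\Omega_t)+n_t|S\cap\Omega_t|\big).$$
Adding over the two level sets,
$$k-\Delta(\Psi)\leq\sum_t4^{-k}|\Omega_t|\Big(\frac{|I(t)|}2+n_t-\Delta(\Psi|_{\Omega_t})\Big).$$
Under the weights $4^{-k}|\Omega_t|$, the $t_i$ take the values $0,-1,1$ with probabilities $\frac12,\frac14,\frac14$. So the mean of $|I(t)|/2+n_t$ is $k(\frac14+\frac14+\frac24)=k$.
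\end{proof}

We need one lower bound for the defect.

\begin{lemma}\label{LemSymmetric}
Let $Q$ be a power of $p$, let $k=4Q^2$, and let $\varphi:\{0,\dots,k\}\to\{0,1\}$. Let $N$ be the number of $s$ with $k/2-Q\leq s<k/2$ and $\varphi(s)\neq\varphi(s+Q)$. Then $\Phi(z)=\varphi(|z|)$ satisfies $\Delta(\Phi)\gg\sqrt k\,(N/Q)^2$.
\end{lemma}

\begin{proof}
For $i\leq k/2$ put $\lambda_i=k-2i$. For $c=0,1$ let $d_{i,c}(l)$ be the dimension of the span of $\binom\cdot0,\dots,\binom\cdot l$ on $\varphi^{-1}(c)\cap[i,k-i]$. For $0\leq l\leq\lambda_i$ put
$$e_i(l)=d_{i,0}(l)+d_{i,1}(l)-(l+1).$$
Then $e_i(l)\geq0$, $e_i(\lambda_i)=0$ and $e_i(l+1)\geq e_i(l)-1$.

Apply Lemma \ref{LemBallot}(ii) to $J=\varphi^{-1}(c)$, with $\Psi_i$ a basis chosen greedily among the binomials. This gives
$$\sum_{c=0,1}\td(\Phi^{-1}(c))\leq\sum_ib_i\Big(i(\lambda_i+1)+\sum_{l=0}^{\lambda_i}\big(\lambda_i-l-e_i(l)\big)\Big).$$
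As $i+\lambda_i/2=k/2$ and $\sum_ib_i(\lambda_i+1)=2^k$, it follows that
$$2^k\Delta(\Phi)\geq\sum_ib_i\sum_le_i(l).$$

Let $i\leq k/2-Q$. The binomials with $l<Q$ span the $Q$-periodic functions. So $e_i(Q-1)$ is the number of residue classes modulo $Q$ on whose intersection with $[i,k-i]$ the function $\varphi$ is not constant. This is at least $N$, and therefore $\sum_le_i(l)\geq N^2/2$. Finally,
$$\sum_{i\leq k/2-Q}b_i=\binom k{k/2-Q}\gg\frac{2^k}Q.\qedhere$$
\end{proof}

The defect is built from ranks of matrices. The last lemma of this section shows that such ranks cannot distinguish two suitable slices.

\begin{lemma}\label{LemSlices}
Let $Q$ be a power of $p$, let $1\leq D\leq Q\leq K/3$ with $K\equiv Q\pmod2$, and put $s=(K-Q)/2$. Let $M(z)$ be an $R\times R$ matrix of polynomials of degree at most $D$ on $\{0,1\}^K$. Then
$$\Big|\E_{|z|=s}\rk M(z)-\E_{|z|=s+Q}\rk M(z)\Big|\leq R\Big(\frac{6DQ}K+e^{-2Q^2/K}\Big).$$
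\end{lemma}

\begin{proof}
Write $\Sigma=\Sigma_s$ and $\Sigma'=\Sigma_{s+Q}=\Sigma_{K-s}$. Let $U$ and $U_0$ be the spaces of restrictions to $\Sigma\cup\Sigma'$ of polynomials of degree at most $s$ and $s-D$ respectively.

By Lemma \ref{LemBallot}(ii), the $2^K$ functions $z^A\binom{|z|}l$, with $A$ a ballot set and $l\leq K-2|A|$, form a basis for the whole cube. Those with $|A|+l\leq s$ have degree at most $s$, and their number is $\sum_{i\leq s}b_i(s-i+1)=\sum_{i\leq s}\binom Ki$. Hence they span the polynomials of degree at most $s$. If $l<Q$, then $\binom{|z|}l$ is constant on $\Sigma\cup\Sigma'$. If $l\geq Q$, then $|A|\leq s-Q$, and on $\Sigma\cup\Sigma'$ the product is a combination of $z^A$ and $z^A1_\Sigma$. Therefore $\dim U\leq\binom Ks+\binom K{s-Q}$.

By Lemma \ref{LemBallot}(i), the restriction $U\to\bF_p^{\Sigma'}$ is onto, so its kernel has dimension at most $\binom K{s-Q}$. By the same lemma, the image of $U_0$ in $\bF_p^\Sigma$ has dimension at least $\binom K{s-D}$.

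Pointwise multiplication by $M$ maps $U_0^R$ into $U^R$. Let $t$ be the dimension of the image. Restricting the image to $\Sigma$ and to $\Sigma'$ gives
$$\sum_{z\in\Sigma}\rk M(z)-R\Big(\binom Ks-\binom K{s-D}\Big)\leq t\leq\sum_{z\in\Sigma'}\rk M(z)+R\binom K{s-Q}.$$
For $0\leq i<D$ we have $\binom K{s-i-1}\big/\binom K{s-i}=1-\frac{Q+2i+1}{K-s+i+1}\geq1-\frac{6Q}K$. Moreover $\binom K{s-Q}\big/\binom Ks\leq\big(\frac{K-Q}{K+Q}\big)^Q\leq e^{-2Q^2/K}$. Dividing by $|\Sigma|=|\Sigma'|=\binom Ks$ gives one of the two inequalities. The other follows on substituting $z\mapsto\one-z$.
\end{proof}

Finally, we extend the defect to functions $\varphi$ with values in the closed unit disc. Let $\omega$ be uniform on the unit circle and $\sigma$ uniform on $[-1,1]$, independently, and set
$$\varphi^{\omega,\sigma}=1_{\re(\omega\varphi)>\sigma},\qquad\Delta(\varphi)=\E_{\omega,\sigma}\Delta(\varphi^{\omega,\sigma}).$$
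Then $\Delta(\theta\varphi)=\Delta(\varphi)$ for $|\theta|=1$, and Lemmas \ref{LemSubadd} and \ref{LemDiagonal} remain valid. Two points $u,u'$ of the disc are separated by the random half-plane with probability $|u-u'|/\pi$. So Lemma \ref{LemBasic}(ii) and Jensen's inequality give
\begin{equation}\label{EqLipschitz}
|\Delta(\varphi)-\Delta(\varphi')|\leq2\sqrt k\,\Big(\E_z|\varphi(z)-\varphi'(z)|\Big)^{1/2}.
\end{equation}

\section{Separation of major and minor arcs}\label{SecSeparation}

Until the end of Section \ref{SecProp} we assume Hypothesis \ref{HypMain} and the following.

\begin{notation}\label{NotPar}
The integer $m$ is large in terms of $p$, and $\eta=\log D/\log m$ satisfies $(\log m)^{-1/4}\leq\eta\leq10^{-4}$. Let $Q$ be the least power of $p$ with $Q\geq D^3$, and put
$$r=\Big\lfloor\frac1{1000\eta}\Big\rfloor,\qquad\epsilon=\frac1r,\qquad k=4Q^2,\qquad\ell_j=k^{5j+1}.$$
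\end{notation}

These choices give
\begin{equation}\label{EqSizes}
\begin{gathered}
\epsilon\asymp\eta,\qquad\epsilon\geq(\log m)^{-1/4},\qquad D\geq\exp\big((\log m)^{3/4}\big),\\
D^6\leq k\leq D^7\leq m^{1/1000},\qquad\ell_r\leq m^{1/20}.
\end{gathered}
\end{equation}
Most averages below are over intervals or residue classes with at least $X2^{-2\ell_r}$ elements. Translating the variable by at most $T2^{m/2}$ changes such an average of a bounded function by $O(2^{-m/4})$. We use this without further comment.

For $0\leq j\leq r$, let $\cC_j$ be the class of functions
$$g(n)=\Theta\big(f(c_1n),\dots,f(c_Nn)\big),$$
where $N\leq2^j$, the $c_i$ are positive integers at most $2^{\ell_j}$, and $\Theta$ is any map from $\{0,1\}^N$ to the closed unit disc.

\begin{proposition}\label{PropRegular}
There exist $0\leq j<r$, $g\in\cC_j$, $Y\in[X2^{-\ell_j},X]$, $P\in[2^{k^4\ell_j},2^{\ell_{j+1}/2}]$, a set $\cA$ of primes in $(P,(1+\epsilon)P]$, and numbers $\theta_a$ of modulus $1$, with the following properties.
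\begin{enumerate}[(i)]
\item $|\E_{n\leq X}\beta(n)f(n)|^2\leq2|\E_{n\leq Y}\beta(n)\overline{g(n)}|+\epsilon$.
\item $\E_{n\leq Y/P}|\theta_ag(an)-\theta_{a'}g(a'n)|^2\ll\epsilon$ for all $a,a'\in\cA$.
\item Every even integer $0\leq v\leq\epsilon P/4$ equals $a_1+a_2-a_3-a_4$ for some $a_1,\dots,a_4\in\cA$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define
$$\cE(g,Y)=\E_{n\leq Y}\big(2\re(\beta(n)\overline{g(n)})-|g(n)|^2\big)\leq1,$$
and let $\cE_j$ be its supremum over $g\in\cC_j$ and $Y\in[X2^{-\ell_j},X]$. With $c=\E_{n\leq X}\beta(n)f(n)$, the choice $g=cf$ shows that $\cE_0\geq|c|^2$. The sequence $\cE_j$ is nondecreasing, so $\cE_{j+1}\leq\cE_j+\epsilon$ for some $j<r$. Choose $g$ and $Y$ at level $j$ with $\cE(g,Y)\geq\cE_j-\epsilon$. This gives (i).

Let $F=2\re(\beta\bar g)-|g|^2$. Elliott's dual form of the Tur\'an--Kubilius inequality \cite[Lemma 4.7]{E79} gives
$$\sum_{a\leq\sqrt Y}\frac1a\Big|\E_{n\leq Y/a}F(an)-\E_{n\leq Y}F(n)\Big|^2\ll1.$$
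Call $a$ bad if the absolute value exceeds $\epsilon$. The reciprocals of the bad primes sum to $O(\epsilon^{-2})=O((\log m)^{1/2})$. The reciprocals of all primes between $2^{k^4\ell_j}$ and $2^{\ell_{j+1}/2}$ sum to $\log k+O(1)\gg(\log m)^{3/4}$. So in some interval $(P,(1+\epsilon)P]$ in this range, the proportion of bad primes is $O((\log m)^{-1/4})$. Let $\cA$ consist of the other primes in that interval.

For $a\in\cA$ choose $\theta_a$ so that $g_a(n)=\theta_ag(an)$ satisfies $\E_{n\leq Y/a}\beta(n)\overline{g_a(n)}\geq0$. We have $|\beta(a)|\leq1$, and $\beta(an)=\beta(a)\beta(n)$ unless $a\mid n$. Hence
$$\cE(g_a,Y/a)\geq\E_{n\leq Y/a}F(an)-O(1/a)\geq\cE_j-O(\epsilon).$$
Replacing $Y/a$ by $Y/P$ costs $O(\epsilon)$. For $a,a'\in\cA$ we have $\frac12(g_a+g_{a'})\in\cC_{j+1}$, and $Y/P\geq X2^{-\ell_{j+1}}$. The parallelogram law now gives
$$\cE_j-O(\epsilon)+\frac14\E_{n\leq Y/P}|g_a(n)-g_{a'}(n)|^2\leq\cE\Big(\frac{g_a+g_{a'}}2,\frac YP\Big)\leq\cE_j+\epsilon,$$
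which is (ii).

Let $R(n)$ count the representations $n=a_1+a_2-a_3$ by primes in $(P,(1+\epsilon)P]$, and put $R_*=(\epsilon P)^2/\log^3P$. Since $\epsilon\geq1/\log P$, Vinogradov's three primes theorem applies to this interval with its usual proof \cite[Chapter 3]{V97}. It gives $R(n)\ll R_*$ for all $n$, and $R(n)\gg R_*$ for odd $n\in[P,P+\frac54\epsilon P]$. Let $\pi_*$ be the number of primes in the interval. Then $v=a_1+a_2-a_3-a_4$ has $\sum_{a_4}R(v+a_4)\gg\pi_*R_*$ solutions. Those in which some variable is bad number $O((\log m)^{-1/4}\pi_*R_*)$. This proves (iii).
\end{proof}

Fix the objects supplied by Proposition \ref{PropRegular}, and put
\begin{equation}\label{EqModulus}
W=2^{\ell_j},\qquad B=4W^2,\qquad L=3k^3,\qquad q=2QB^LT.
\end{equation}
Then $B^{L+1}\leq P^{1/4}$ and $qW\leq TP$. Write $g=g^\sharp+g^\flat$, where the major arc part is $g^\sharp(n)=\E_{w\leq W}g(n-qw)$. Translating $n$, we obtain
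\begin{equation}\label{EqSplit}
\begin{aligned}
\Big|\E_{n\leq Y}\beta(n)\overline{g(n)}\Big|\leq{}&\E_{n\leq Y}\Big|\E_{w\leq W}\beta(n+qw)\Big|\\
&+\max_{w\leq W}\E_{n\leq Y}|g(n+qw)-g(n)|+O(\epsilon).
\end{aligned}
\end{equation}
The first term accounts for $g^\sharp$ and the second for $g^\flat$.

\section{Major arc estimate}\label{SecMajor}

\begin{definition}\label{DefM}
Let
$$M_p(\beta;X)=\sup\frac1Z\Big|\sum_{n\leq Z}\beta(n)\chi(n)n^{i\tau}\Big|,$$
where $Xe^{-\sqrt{\log X}}\leq Z\leq2X$, $|\tau|\leq X$, and $\chi$ is a Dirichlet character whose modulus is at most $X$ and divides a power of $2p$. If $\beta$ is real-valued, the supremum is restricted to $\tau=0$ and real $\chi$.
\end{definition}

\begin{proposition}\label{PropMajor}
$\displaystyle\E_{n\leq Y}\Big|\E_{w\leq W}\beta(n+qw)\Big|\ll\epsilon^{1/2}+M_p(\beta;X).$
\end{proposition}

We use the following result. It combines Theorem 1.5 and Corollary 1.6 of \cite{KMT23} with the description of the admissible moduli in \S3.2 of that paper. Here $\varphi$ is Euler's function.

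\begin{theorem}[Klurman--Mangerel--Ter\"av\"ainen]\label{ThmKMT}
Let $Z\geq h\geq10q'$ and $(\log(h/q'))^{-1/200}\leq\epsilon\leq1$. Assume that:
\begin{enumerate}[(a)]
\item for every $y\geq(h/q')^{\epsilon^2}$, at most $\pi(y)/100$ primes up to $y$ divide $q'$;
\item no $L(s,\chi)$, with $\chi$ modulo $q'$ of conductor greater than $Z^{\epsilon^{200}}$, vanishes for $\re s\geq1-\epsilon^{-100}\log\log Z/\log Z$ and $|\operatorname{Im}s|\leq3Z$.
\end{enumerate}
Then for every $1$-bounded multiplicative $\beta$ there are a character $\chi$ modulo $q'$ and $|\tau|\leq Z$ such that, with $\mathfrak m=\frac1{3Z}\sum_{n\leq3Z}\beta(n)\overline{\chi(n)}n^{-i\tau}$,
$$\int_Z^{2Z}\sum_{\substack{b\bmod q'\\(b,q')=1}}\bigg|\sum_{\substack{x<n\leq x+h\\n\equiv b\ (q')}}\beta(n)-\frac{\chi(b)\mathfrak m}{\varphi(q')}\int_x^{x+h}v^{i\tau}dv\bigg|^2dx\ll\epsilon\varphi(q')Z\Big(\frac h{q'}\Big)^2.$$
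If $\beta$ is real-valued, one may take $\tau=0$, and omit the subtracted term unless $\chi$ is real.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{PropMajor}]
Write $n=dn'$, where $d$ divides a power of $2p$ and $(n',2p)=1$. The sum of $d^{-1/2}$ over all such $d$ is bounded, so the $n\leq Y$ with $d>\epsilon^{-2}$ form a proportion $O(\epsilon)$. For $d\leq\epsilon^{-2}$ we have $2pd\mid q$. With $q'=q/d$, this gives $\beta(n+qw)=\beta(d)\beta(n'+q'w)$. Discard $n'\leq\epsilon Y/d$ and split the rest dyadically. It then suffices to prove
\begin{equation}\label{EqDyadic}
\sum_{\substack{Z<n'\leq2Z\\(n',q')=1}}\Big|\E_{w\leq W}\beta(n'+q'w)\Big|^2\ll\big(\epsilon+M_p(\beta;X)^2\big)Z
\end{equation}
for $\epsilon^3Y/2\leq Z\leq Y/2$.

We apply Theorem \ref{ThmKMT} with $h=q'W$. The size conditions and (a) follow from \eqref{EqSizes}, because $\log W\gg D$ and $q'$ has at most two prime factors. For (b) we use Iwaniec's theorem \cite{I74}. For moduli at most $Z$ that divide a power of $2p$, it shows that non-real characters have no zeros with
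$$\re s\geq1-c_p(\log Z\log\log Z)^{-3/4},\qquad|\operatorname{Im}s|\leq3Z.$$
This region contains the one in (b), since $\epsilon\geq1/\log\log Z$. The real characters have conductor at most $8p<Z^{\epsilon^{200}}$.

For $n'\leq x<n'+q'$, the integers in $(x,x+h]$ congruent to $n'$ are exactly $n'+q'w$, $1\leq w\leq W$. Also $q'/\varphi(q')\leq3$, and $|\mathfrak m|\leq M_p(\beta;X)$ whenever the subtracted term is present. Hence
$$q'\sum_{\substack{Z<n'\leq2Z-q'\\(n',q')=1}}\Big|\sum_{w\leq W}\beta(n'+q'w)\Big|^2\ll\big(\epsilon+M_p(\beta;X)^2\big)q'ZW^2.$$
As $q'\leq\epsilon Z$, this proves \eqref{EqDyadic}.
\end{proof}

\section{Minor arc estimate}\label{SecMinor}

\begin{proposition}\label{PropMinor}
For every $1\leq w\leq W$, $\ \E_{n\leq Y}|g(n+qw)-g(n)|\ll\epsilon^{1/8}$.
\end{proposition}

Call a vector $\by$ of nonnegative integers \emph{spread} if, for every integer $1\leq c\leq W$, the numbers $cy_i$ have pairwise disjoint sets of nonzero binary digits and have sum less than $2^m$.

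\begin{lemma}\label{LemSpread}
Let $\by\in\bZ^K$ be spread and $x\in\bZ$. For all $\omega,\sigma$ there is a random $\{0,1\}$-valued polynomial of degree at most $D^2$ which, at each $z\in\{0,1\}^K$, equals $g^{\omega,\sigma}(x+Tz\cdot\by)$ with probability at least $1-m^{-1/2}$.
\end{lemma}

\begin{proof}
The function in question is a Boolean function of at most $2^r$ values $f(cx+Th)$, where $c\leq W$ and $h=z\cdot c\by$. Each binary digit of $h$ is either $0$ or one of the $z_i$. Substitute the polynomials from Lemma \ref{LemTranslate}. The degree is $O(2^rD\log^2m)$ and the error probability is at most $2^r/m$. Both are acceptable by \eqref{EqSizes}.
\end{proof}

From now on, vectors in $\bZ^k$ have entries of absolute value at most $2^{m/4}$. Those constructed below are much smaller, by \eqref{EqSizes}. For $\by\in\bZ^k$ put
$$\Delta_x(\by)=\Delta\big(z\mapsto g(x+Tz\cdot\by)\big),\qquad\rho(\by)=k^{-1/2}\E_{x\leq Y}\Delta_x(\by).$$

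\begin{lemma}\label{LemRho}\leavevmode
\begin{enumerate}[(i)]
\item If $\by$ is spread, then $\rho(\by)\leq O(\epsilon)$.
\item For all $\by,\by'$, $\ \rho(\by\pm\by')\leq2\rho(\by)+2\rho(\by')+O(\epsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lemmas \ref{LemSpread} and \ref{LemBasic} give $\rho(\by)\leq D^2k^{-1/2}+2m^{-1/4}$.

(ii) Substituting $z\mapsto\one-z$ and translating $x$ gives $\rho(-\by')=\rho(\by')+O(\epsilon)$, so we treat the plus sign. For $I\subseteq\{1,\dots,k\}$, define $\rho_I$ like $\rho$, with the same factor $k^{-1/2}$, but using the cube $\{0,1\}^I$ and the entries indexed by $I$. Let
$$\Psi_x(z,z')=g(x+Tz\cdot\by+Tz'\cdot\by').$$
By Lemma \ref{LemSubadd},
$$k^{-1/2}\E_{x\leq Y}\Delta(\Psi_x)\leq\rho(\by)+\rho(\by')+O(\epsilon).$$
On $\Omega_t$, the function $\Psi_x$ is $g(x_t+T\sum_{i\in I(t)}z_i(y_i+y_i'))$, where $x_t-x$ is independent of $x$. Under the weights of Lemma \ref{LemDiagonal}, $I(t)$ is a uniformly random subset $I$. That lemma therefore gives
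$$\E_I\rho_I(\by+\by')\leq\rho(\by)+\rho(\by')+O(\epsilon).$$
Finally, Lemma \ref{LemSubadd} gives $\rho(\by+\by')\leq\rho_I(\by+\by')+\rho_{I^c}(\by+\by')+O(\epsilon)$ for every $I$. Average this over $I$.
\end{proof}

The next statement is proved in Section \ref{SecProp}.

\begin{proposition}\label{PropEqui}
For every $a\in\cA$ and $\by\in\bZ^k$,
$$k^{-1/2}\E_{n\leq Y/a}\Delta_{an}(\by)=\rho(\by)+O(\epsilon).$$
\end{proposition}

\begin{corollary}\label{CorDilate}
For $a,a'\in\cA$ and $\bt\in\bZ^k$, $\ \rho(a'\bt)=\rho(a\bt)+O(\epsilon^{1/4})$.
\end{corollary}

\begin{proof}
Write $g_a(n)=\theta_ag(an)$. By Proposition \ref{PropEqui} and the invariance of $\Delta$ under rotations,
$$\rho(a\bt)=k^{-1/2}\E_{n\leq Y/P}\Delta\big(z\mapsto g_a(n+Tz\cdot\bt)\big)+O(\epsilon).$$
The same holds for $a'$. Now apply \eqref{EqLipschitz}, Jensen's inequality and Proposition \ref{PropRegular}(ii).
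\end{proof}

\begin{proof}[Proof of Proposition \ref{PropMinor}]
Call $\by$ \emph{tame} if $\rho(\by)\leq O(\epsilon^{1/4})$. By Lemma \ref{LemRho}, spread vectors are tame, and so are signed sums of boundedly many tame vectors. We show that the constant vector $y\one$, with $y=2wB^L$, is tame.

\emph{Step 1: a sparse multiplier.} For $1\leq i\leq k$ let $e_i=i+2ki^2<L$. The differences $e_i-e_{i'}$ with $i\neq i'$ are nonzero and distinct. Indeed, the residue modulo $2k$ determines $i-i'$, and then the difference itself determines $i+i'$. Put
$$\be=(B^{e_i})_{i\leq k},\qquad u=2w\sum_{i\leq k}B^{L-e_i}\leq P^{1/4}.$$
Then
\begin{equation}\label{EqPile}
u\be=y\one+\bs,\qquad s_i=2w\sum_{i'\neq i}B^{L+e_i-e_{i'}}.
\end{equation}
Since $2wW<B$, the vector $\bs$ is spread. So is $2^\nu\be$ for $0\leq\nu\leq\log_2P$.

\emph{Step 2: division by a prime.} Fix $a\in\cA$ and let $B_1=2^{2\ell_{j+1}}$. Choose $0\leq r_i<a$ with $B^{e_i}+r_iB_1^i\equiv0\pmod a$, and put
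$$\br=(r_iB_1^i)_{i\leq k},\qquad\bt=\frac{\be+\br}a\in\bZ^k.$$
Since $Wua<B_1$, the vectors $u\br$ and $2^\nu\br$ are spread. Hence $a2^\nu\bt=2^\nu\be+2^\nu\br$ is tame. By Corollary \ref{CorDilate}, $a'2^\nu\bt$ is tame for all $a'\in\cA$ and $0\leq\nu\leq\log_2P$.

\emph{Step 3: recombination.} Let $\nu_0=\lfloor\frac12\log_2P\rfloor$. The integer $au$ is even and at most $2P^{5/4}$. So
$$au=v_0+v_12^{\nu_0}+v_22^{2\nu_0}$$
with even $v_i$ satisfying $0\leq v_i\leq2\sqrt P\leq\epsilon P/4$. By Proposition \ref{PropRegular}(iii), $au\bt$ is a signed sum of twelve vectors $a'2^\nu\bt$, and is therefore tame. By \eqref{EqPile},
$$y\one=au\bt-u\br-\bs$$
is tame as well.

\emph{Step 4: periodicity.} Apply Lemma \ref{LemSymmetric} to $\varphi(s)=g^{\omega,\sigma}(x+Tys)$, and let $N=N(x,\omega,\sigma)$ be the number defined there. By Cauchy--Schwarz,
$$\Big(\E_{x\leq Y}\E_{\omega,\sigma}\frac NQ\Big)^2\ll\rho(y\one)\leq O(\epsilon^{1/4}).$$
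Since $TyQ=qw$, the average in brackets equals $\frac1\pi\E_{x\leq Y}|g(x+qw)-g(x)|+O(\epsilon)$. The proposition follows.
\end{proof}

\section{Proof of Proposition \ref{PropEqui}}\label{SecProp}

Fix $\omega$ and $\sigma$, and write $\Phi_x(z)=g^{\omega,\sigma}(x+Tz\cdot\by)$. For $c\in\{0,1\}$ and $0\leq i<k$, let $M_{c,i}(x)$ be the $2^k\times2^k$ matrix over $\bF_p$ whose entry at $(z,A)$ is
$$1_{\Phi_x(z)=c}\,1_{|A|\leq i}\,z^A.$$
Its rank is the value at $i$ of the Hilbert function of $\Phi_x^{-1}(c)$. Hence
$$\Delta(\Phi_x)=-\frac k2+2^{-k}\sum_{c=0,1}\sum_{i<k}\rk M_{c,i}(x).$$
Let $M$ be one of these $2k$ matrices. Let $F(b)$ be the average of $2^{-k}\rk M(x)$ over $1\leq x\leq Y$ with $x\equiv b\pmod a$. As $k\leq m^{1/1000}$, it suffices to prove that
\begin{equation}\label{EqClasses}
F(b)=F(0)+O(m^{-1/10})\qquad\text{for every }b.
\end{equation}

Let $Q'$ be a power of $p$ in $[m^{3/10},pm^{3/10})$. Choose $K\in[\sqrt m,\sqrt m+2]$ with $K\equiv Q'\pmod2$, and put $s=(K-Q')/2$. Since $a$ is coprime to $2p$, there is $b'$ with $Q'b'\equiv b\pmod a$. With $B_1=2^{2\ell_{j+1}}$ as before, there are also $0\leq r_l<a$ such that $y_l'=r_lB_1^l$ satisfies
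$$Ty_l'\equiv b'\pmod a,\qquad1\leq l\leq K.$$
The vector $\by'\in\bZ^K$ is spread, and its entries sum to at most $2^{m^{3/5}}$.

Fix $x$. For each $z\in\{0,1\}^k$, apply Lemma \ref{LemSpread}, with base point $x+Tz\cdot\by$, to the function $\zeta\mapsto\Phi_{x+T\zeta\cdot\by'}(z)$ on $\{0,1\}^K$. Substituting these polynomials into the rows of $M$ gives a random matrix $\widetilde M(\zeta)$ with entries of degree at most $D^2$. For each $\zeta$, it differs from $M(x+T\zeta\cdot\by')$ in at most $2^km^{-1/2}$ rows on average. So the two ranks differ by at most that much on average. Lemma \ref{LemSlices}, applied to $\widetilde M$, gives
\begin{multline*}
2^{-k}\Big|\E_{|\zeta|=s}\rk M(x+T\zeta\cdot\by')-\E_{|\zeta|=s+Q'}\rk M(x+T\zeta\cdot\by')\Big|\\
\ll m^{-1/2}+\frac{D^2Q'}K+e^{-2Q'^2/K}\ll m^{-1/10}.
\end{multline*}
Now average over $1\leq x\leq Y$ with $x\equiv-sb'\pmod a$. The point $x+T\zeta\cdot\by'$ is congruent to $0$ when $|\zeta|=s$, and to $b$ when $|\zeta|=s+Q'$. This proves \eqref{EqClasses}.\qed

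\section{Proof of the main theorem}\label{SecFinal}

\begin{theorem}\label{ThmGeneral}
Under Hypothesis \ref{HypMain},
$$\Big|\E_{n\leq X}\beta(n)f(n)\Big|\ll_p\Big(\frac{\log D}{\log\log H}\Big)^{1/64}+M_p(\beta;X)^{1/2}.$$
\end{theorem}

\begin{proof}
We may assume that $m$ is large in terms of $p$ and that $\log D/\log m\leq10^{-4}$, since otherwise the bound is trivial. Increase $D$, if necessary, to $\lceil\exp((\log m)^{3/4})\rceil$. Then Notation \ref{NotPar} applies. In terms of the original $D\geq2$, we have $\epsilon\ll(\log D/\log\log H)^{1/4}$. Combining Proposition \ref{PropRegular}(i), \eqref{EqSplit}, and Propositions \ref{PropMajor} and \ref{PropMinor}, we get
$$\Big|\E_{n\leq X}\beta(n)f(n)\Big|^2\ll\epsilon^{1/8}+M_p(\beta;X).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain} and Corollary \ref{CorLegendre}]
Let $\beta$ be the M\"obius function, the Liouville function or the Legendre symbol. The real characters in Definition \ref{DefM} are periodic modulo $8p$. In the first two cases, the prime number theorem in arithmetic progressions gives $M_p(\beta;2X)\ll1/\log X$. In the third case the same bound, with a constant depending also on $\delta$, follows from Burgess's estimate \cite{Bu62} after splitting into residue classes modulo $8p$.

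Fix $0\leq o<H$. The progressions $\{x+Th:0\leq h<H\}$ with $\lfloor x/T\rfloor\equiv o\pmod H$ partition $\bZ$, and those with $1\leq x\leq X$ lie in $[1,2X]$. On each of the latter, choose a function that attains the supremum in \eqref{EqMain}. Keep it if the resulting sum is positive, and use the zero function on all other blocks. Then Hypothesis \ref{HypMain} holds with $2X$ in place of $X$. The same is true if we keep the negative sums instead. By Theorem \ref{ThmGeneral}, the sum of the suprema over these $x$ is $\ll X(\log D/\log\log H)^{1/64}$. Summing over $o$ gives \eqref{EqMain}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorCircuit}]
The phase $e^{2\pi i\Pi/p}$ is a combination, with bounded coefficients, of the $p$ indicators $1-(\Pi-c)^{p-1}$. These have degree at most $(p-1)D$. An $\AC[p]$ circuit of depth $d$ and size $S$ has probabilistic degree at most $(C_p\log S)^d$, by Razborov and Smolensky \cite{R87,Sm87}.
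\end{proof}

\begin{proof}[Proof of Corollary \ref{CorGlobal}]
Let $m=\lceil(n/I)^{1/2}\rceil$. There are $\lfloor n/m\rfloor$ disjoint windows of $m$ consecutive digits. In one of them, starting at position $i_0$ say, the probabilities in the hypothesis sum to $O(mI/n)=O(1/m)$. Put $T=2^{i_0}$ and $H=2^m$. Fixing the digits outside the window partitions $\{0,\dots,X-1\}$ into blocks.

If $x$ and $x'$ are independent uniform points of a random block, then changing one digit at a time shows that $\Pr(\phi(x)\neq\phi(x'))\ll1/m$. So we can choose a value $y$ for each block such that $\phi(x)=y$ for all but $O(X/m)$ values of $x$. Let $f$ equal the corresponding $f_y$ on each block, and $0$ outside $\{0,\dots,X-1\}$. Then $f$ satisfies Hypothesis \ref{HypMain}. As $\log\log H\asymp\log(n/I)$, Theorem \ref{ThmGeneral} gives the result.
\end{proof}

\end{document}
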